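# Carleson's ε² conjecture in arbitrary codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1\le d<n$ and let $E\subset\mathbb R^n$ be closed and connected. We measure how far $E\cap\partial B(x,r)$ is from a great $(d-1)$-sphere by a coefficient $\varepsilon(x,r)$ of Hausdorff content type. We prove that, up to an $\mathcal H^d$-null set, $E$ has a tangent $d$-plane at $x$ exactly when $\int_0^1\varepsilon(x,r)^2\,dr/r<\infty$. A version with linking numbers applies to every embedded topological sphere, and for planar Jordan curves it is Carleson's $\varepsilon^2$ conjecture. For connected Ahlfors regular sets we also characterize uniform rectifiability. This answers, for connected sets, the higher-codimension question of Casey, Tolsa and Villa.

## 1. Introduction

### Previous results

Write $B(x,r)$ for an open ball and $S(x,r)$ for its boundary. For a planar Jordan curve, let $I^\pm$ be the longest arcs of $S(x,r)$ in the two complementary domains, and put
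$$\varepsilon_{\rm Car}(x,r)=\max_\pm\big|\pi-\mathcal H^1(I^\pm)/r\big|.$$
Carleson conjectured that, up to zero length, the two-sided tangent points of the curve are those where $\int_0^1\varepsilon_{\rm Car}^2\,dr/r<\infty$. Finiteness at tangent points is due to Bishop; see [BCGJ]. Jaye, Tolsa and Villa [JTV] proved the converse.

The later work concerns codimension one.

- Fleschler, Tolsa and Villa [FTV] proved a rectifiability theorem for a spherical coefficient attached to two disjoint Borel sets. Under the capacity density condition they characterized tangent points by a spectral coefficient.
- Casey, Tolsa and Villa [CTV] proved a Carleson measure version for Ahlfors regular boundaries.
- Casey, Engelstein and Toro [CET], and Tolsa and Wang [TW], characterized $C^{1,\alpha}$ regularity by power decay of such coefficients.

In [CTV, §1.3] the authors write that "a main issue that remains open is that of analogues in higher-codimension". They note that a coefficient has to be found, and that the compactness method of [JTV, FTV] "seems altogether unfeasible" there. I know of no previous solution, even for curves in $\mathbb R^3$.

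For coefficients defined on solid balls, tangent points were characterized by Bishop and Jones [BJ] in the plane, and by Villa [V] and Hyde and Villa [HV] in all dimensions. Spherical coefficients are harder because the approximating plane may oscillate arbitrarily with the radius.

### The coefficients

The key idea of [V], building on [AS], is to measure flatness with Hausdorff content, which remains useful when $\mathcal H^d|_E$ is not $\sigma$-finite. We apply this idea on spheres.

Fix $1\le d<n$ and $m=n-d$. Let $E\subset\mathbb R^n$ be closed and $x\in E$. A *cover at $(x,r)$* consists of a $d$-plane $V\ni x$ and finitely many balls $B(z_i,r_i)$, centred on the *equator* $V\cap S(x,r)$, that cover $(E\cup V)\cap S(x,r)$. Its *cost* is $\sum_i(r_i/r)^d$. Define
$$\varepsilon(x,r)=\inf\{\text{cost of a cover all of whose balls meet }E\}.$$

Points of $E\cap S(x,r)$ at distance more than $\tau$ from $V$ lie in balls with $r_i>\tau$. Hence the cost dominates a constant times the Choquet integral
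$$r^{-d}\int_{E\cap S(x,r)}\operatorname{dist}(y,V)\,d\mathcal H^{d-1}_\infty(y),$$
which is the spherical form of the coefficient in [V].

To replace the two sides of a planar curve, fix any homomorphism
$$\lambda:\widetilde H_{m-1}(\mathbb R^n\setminus E;\mathbb Z_2)\to\mathbb Z_2 .$$
An $(m-1)$-sphere disjoint from $E$ *links* $E$ if $\lambda$ equals $1$ on its class. If $E$ is a compact connected topological $d$-manifold without boundary, this homology group is $\mathbb Z_2$ by Alexander duality, and the isomorphism is the canonical choice of $\lambda$.

The *normal spheres* of a cover are the fibres, over $V\cap B(x,r)$, of the orthogonal projection $S(x,r)\to V$. Define
$$\varepsilon_\lambda(x,r)=\inf\{\text{cost of a cover in which every normal sphere disjoint from the balls links }E\}.$$

A point $x\in E$ is a *tangent point* if there is a $d$-plane $T\ni x$ with $\operatorname{dist}(y,T)=o(|y-x|)$ as $y\to x$ in $E$. It is a *linked tangent point* if, in addition, $S(x,r)\cap(x+T^\perp)$ links $E$ for all small $r$.

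For a planar Jordan curve, linked tangents are two-sided tangents, and $\varepsilon_\lambda\approx\varepsilon_{\rm Car}$. Indeed, a cheap cover leaves two nearly semicircular arcs, and linking says that they lie in different complementary domains. Conversely, if $\varepsilon_{\rm Car}$ is small, the complement of $I^+\cup I^-$ lies in two antipodal balls of radius $C\varepsilon_{\rm Car}r$.

### New results

**Theorem A.** *Let $1\le d<n$ and let $E\subset\mathbb R^n$ be closed and connected. For $\mathcal H^d$-almost every $x\in E$:*

1. *$x$ is a tangent point if and only if $\int_0^1\varepsilon(x,r)^2\,\frac{dr}r<\infty$;*
2. *$x$ is a linked tangent point if and only if $\int_0^1\varepsilon_\lambda(x,r)^2\,\frac{dr}r<\infty$.*

*In particular, the sets where these integrals are finite are countably $d$-rectifiable.*

For curves there is a more elementary statement. Let $\varepsilon_H(x,r)$ be $r^{-1}$ times the Hausdorff distance from $E\cap S(x,r)$ to the nearest antipodal pair in $S(x,r)$, truncated at $1$. It equals $1$ if the intersection is empty.

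**Theorem B.** *Let $E\subset\mathbb R^n$ be closed and connected, for instance a Jordan curve. For $\mathcal H^1$-almost every $x\in E$, the set $E$ has a tangent line at $x$ if and only if $\int_0^1\varepsilon_H(x,r)^2\,\frac{dr}r<\infty$.*

Recall that $E$ is Ahlfors $d$-regular if $\mathcal H^d(E\cap B(x,r))\approx r^d$ for $x\in E$ and $r<\operatorname{diam}E$. Uniform rectifiability is meant in the sense of [DS2].

**Theorem C.** *A closed, connected, Ahlfors $d$-regular set $E\subset\mathbb R^n$ is uniformly rectifiable if and only if, for some $C$,*
$$\int_{E\cap B(x_0,R_0)}\int_0^{R_0}\varepsilon(x,r)^2\,\frac{dr}r\,d\mathcal H^d(x)\le CR_0^d\qquad(x_0\in E,\ R_0<\operatorname{diam}E).$$

Theorem A(2) contains the Jordan curve theorem of [JTV]. In codimension one our results complement [FTV, CTV] and do not contain them: we need no capacity condition, but we use a different coefficient and assume connectedness.

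Connectedness cannot be dropped from Theorem A. Add to $\mathbb R^d\times\{0\}$ the points $(2^{-j}k,2^{-j}e)$, where $j\ge1$, $k\in\mathbb Z^d$, and $e\in\mathbb R^m$ is a unit vector. No point $x$ of the plane is a tangent point of the resulting set, yet $\varepsilon(x,r)=0$ for all but countably many $r$.

### Method

There are two main new steps. Lemma 3.1 proves flatness by a compactness argument in a rotational quotient of $\mathbb R^n$. Step 3 of Proposition 4.1 removes the oscillation of the equators and bounds second differences of an approximating graph.

The use of reflections is inspired by the local symmetry condition of David and Semmes [DS1]. The stopping-time scheme is that of [DS1] and Léger [L], as used in [JTV]. Absorption of errors on graphs of small slope appears in [JTV, TW]. The reduction to subsets of finite measure and the cone argument for necessity follow [V].

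## 2. Preliminaries

Implicit constants depend only on $n$ unless stated otherwise. We write $y=(\pi y,y^\perp)\in\mathbb R^d\times\mathbb R^m$. A Borel measure has *$d$-growth* if $\mu(B(y,\rho))\le\rho^d$ for all balls.

A single ball of radius $3r$ shows that $\varepsilon,\varepsilon_\lambda\le3^d$. Both functions are upper semicontinuous. Indeed, the uncovered part of the sphere is compact and disjoint from $E$, so a cover of either kind remains one after a similarity close to the identity.

Suppose a cover has cost $\sigma$ and all its balls meet $E$. With $S=S(x,r)$, we have
$$\sup_{y\in E\cap S}\operatorname{dist}(y,V\cap S)\le\sigma^{1/d}r,\qquad \sup_{z\in V\cap S}\operatorname{dist}(z,E)\le2\sigma^{1/d}r,\tag{2.1}$$
$$\int_{V\cap S}\operatorname{dist}(z,E)\,d\mathcal H^{d-1}(z)\lesssim\sum_i r_i\cdot r_i^{d-1}=\sigma r^d.\tag{2.2}$$

For an affine subspace $P$ with orthogonal projection $\Pi_P$, put
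$$\Phi_P(y)=(\Pi_Py,\operatorname{dist}(y,P))\in P\times[0,\infty).$$
This map is continuous and proper, and
$$|\Phi_P(y)-(x,0)|=|y-x|\qquad(x\in P).\tag{2.3}$$

**Lemma 2.1.** *From a cover of cost $\sigma$ admissible for $\varepsilon_\lambda$, one obtains a cover with the same plane and cost $\lesssim\sigma$ admissible for $\varepsilon$. Hence $\varepsilon\lesssim\varepsilon_\lambda$.*

*Proof.* Keep the balls that meet $E$; they cover $E\cap S$. The part $J$ of the equator that they miss is compact and disjoint from $E$. By compactness and Vitali's lemma there are finitely many disjoint balls $B(w_j,\rho_j)$, with $w_j\in J$ and $\rho_j=\operatorname{dist}(w_j,E)\le r$, whose triples cover $J$. Add these triples, each of which meets $E$.

By (2.3), a ball centred on $V$ is a union of fibres of $\Phi_V$. A normal sphere inside $B(w_j,\rho_j)$ does not link $E$, so it meets, and therefore lies in, an original ball. Thus the original balls cover each $B(w_j,\rho_j)\cap S$.

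Now $\Phi_V(S)$ is a $d$-dimensional hemisphere. The sets $\Phi_V(B(w_j,\rho_j)\cap S)$ are disjoint caps of area $\approx\rho_j^d$, and they are covered by caps of area $\lesssim r_i^d$. Hence $\sum\rho_j^d\lesssim\sum r_i^d$. ∎

**Lemma 2.2.** *Let $M\ge1$, and let $h:V\cap S(x,r)\to[0,Mr]$ be $M$-Lipschitz, where $V\ni x$ is a $d$-plane. For each $\kappa>0$ there are finitely many balls $B(z_i,r_i)$, centred on the equator and with $r_i>h(z_i)$, whose union contains every $\overline B(z,h(z))$, such that*
$$\sum r_i^d\le C_M\int_{V\cap S(x,r)}h\,d\mathcal H^{d-1}+\kappa.$$

*Proof.* Let $\tilde h$ be $h$ plus a small positive constant. Choose finitely many disjoint balls $B_i=B(z_i,\tilde h(z_i)/2M)$ whose triples cover the equator. On the part of the equator in $3B_i$ we have $\tilde h\le\frac52\tilde h(z_i)$, so $r_i=4\tilde h(z_i)$ gives the required inclusions. On the part in $B_i$ we have $\tilde h\ge\frac12\tilde h(z_i)$, so the integral of $\tilde h$ over that part is $\gtrsim_M r_i^d$. ∎

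Fix a smooth radial probability density $\varphi$ on $\mathbb R^d$ supported in $\{1<|v|<2\}$, and put $\varphi_R=R^{-d}\varphi(\cdot/R)$. Let $A:\mathbb R^d\to\mathbb R^m$ be Lipschitz with compact support, and let $D:\mathbb R^d\to[0,\infty)$ be $1$-Lipschitz. Define
$$a_{t,R}(\tau)=A(t)+\nabla(\varphi_R*A)(t)(\tau-t),\qquad W(t,R)=R^{-1}(\varphi_{2R}-\varphi_R)*A(t),$$
$$\Omega(t,R)^2=R^{-d-2}\int_{B(t,10R)}|A-a_{t,R}|^2,\qquad \Delta(t,R)^2=R^{-d-2}\int_{B(t,10R)}D^2.$$
Note that $|\nabla a_{t,R}|\le\operatorname{Lip}A$. We need two standard estimates, of Dorronsoro and Marcinkiewicz type.

**Lemma 2.3.**
$$\iint\Omega^2\,\frac{dR}R\,dt\lesssim\|\nabla A\|_2^2\approx\iint|W|^2\,\frac{dR}R\,dt,\qquad \int_{|t|\le10}\int_{D(t)\le R\le2}\Delta^2\,\frac{dR}R\,dt\lesssim1.$$

*Proof.* For $|v|\le10R$,
$$|e^{i\xi\cdot v}-1-i\xi\cdot v\,\hat\varphi(R\xi)|\lesssim\min(R^2|\xi|^2,1).$$
Also $\int_0^\infty|\hat\varphi(2R\xi)-\hat\varphi(R\xi)|^2R^{-3}\,dR=c|\xi|^2$ with $0<c<\infty$. Plancherel's theorem gives the first assertion.

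If $D(t)\le R$, then $D\le11R$ on $B(t,10R)$. By Fubini, the last integral is at most a constant times
$$\int_{\{|\tau|\le30,\ D(\tau)>0\}}D(\tau)^2\int_{D(\tau)/11}^\infty R^{-3}\,dR\,d\tau\lesssim1.\qquad∎$$

## 3. Flatness

Say that a $d$-plane $P\ni x$ is *$\eta$-close to $E$ at $(x,r)$* if every point of $(E\cup P)\cap B(x,r/\eta)$ is within $\eta r$ of both $E$ and $P$.

**Lemma 3.1.** *For $\theta,\eta\in(0,1)$ there is $\delta=\delta(\theta,\eta)\in(0,1)$ with the following property. Let $E$ be closed and connected, with $x_0\in E$ and $\operatorname{diam}E\ge r/\delta$. Let $\mu$ have $d$-growth and be supported in a compact set $F\subset E$. Suppose that*
$$\mu(B(x_0,r))\ge\theta r^d,\qquad\int_{\delta r}^{r/\delta}\varepsilon(x,\rho)^2\,\frac{d\rho}\rho\le\delta\quad(x\in F).$$
*Then some $d$-plane is $\eta$-close to $E$ at $(x_0,r)$.*

*Proof.* Otherwise there are counterexamples $E_j,F_j,\mu_j$ with $x_0=0$, $r=1$ and $\delta_j\to0$. Restrict $\mu_j$ to $\overline B(0,1)$. Pass to a subsequence along which $E_j\to E_\infty$ in the Kuratowski sense and $\mu_j\to\mu$ weakly. Then $\mu\ne0$ has $d$-growth, and each point of $\operatorname{supp}\mu$ is a limit of points of $F_j$. It suffices to prove that $E_\infty$ is a $d$-plane.

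Let $P$ be an affine subspace of least dimension $k$ with $\mu(P)>0$. By $d$-growth, $k\ge d$. The measure $\nu=\mu|_P$ vanishes on every proper affine subspace of $P$. Translate so that $P$ is linear. Put $\Phi=\Phi_P$ and $Y=\Phi(E_\infty)$, a closed set.

**Step 1: small continua.** Take $y$ in a countable dense subset of $E_\infty$ and $l\in\mathbb N$. The set $U=\Phi^{-1}(B(\Phi(y),1/l))$ is bounded and open. Choose $y_j\in E_j$ tending to $y$.

For large $j$, the closed connected set $E_j$ is not contained in $\overline U$. By the boundary bumping theorem, the component of $y_j$ in $E_j\cap\overline U$ therefore meets $\partial U$. After passing to a diagonal subsequence, these components converge in the Hausdorff metric to a continuum $C_{y,l}$, for every $(y,l)$. The set $\Phi(C_{y,l})$ lies in $\overline B(\Phi(y),1/l)$, contains its centre, and meets its boundary. Let $\mathcal C$ be this countable family of continua.

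Given two distinct points of $P\times[0,\infty)$, the set of $x\in P$ for which $(x,0)$ is equidistant from them is empty or a hyperplane of $P$. It is therefore $\nu$-null. By (2.3), there is a set $X\subset\operatorname{supp}\nu$ of full $\nu$-measure such that
$$I_x(C)=\{|y-x|:y\in C\}$$
is a nondegenerate interval for all $x\in X$ and $C\in\mathcal C$. We claim:

> $(*)$ Let $x\in X$ and $C^1,\dots,C^N\in\mathcal C$. If $\rho$ is interior to every $I_x(C^i)$, then there is a $d$-plane $V\ni x$ such that $V\cap S(x,\rho)$ lies in $E_\infty$ and meets every $C^i$.

Choose $x_j\in F_j$ tending to $x$. The integral hypothesis gives radii $\rho_j\to\rho$ with $\varepsilon_{E_j}(x_j,\rho_j)\to0$. For large $j$, the continuum in $E_j$ approximating $C^i$ has points inside and outside $S(x_j,\rho_j)$, so it meets that sphere. Apply (2.1) and take a limit of the planes. This proves $(*)$.

**Step 2: translation invariance.** For $x\in X$ put $\sigma_x(p,q)=(2x-p,q)$. By $(*)$, each $C_{y,l}$ contains a point $y'$ with $2x-y'\in E_\infty$. Since $\Phi(2x-y')=\sigma_x\Phi(y')$, the point $\sigma_x\Phi(y)$ is within $1/l$ of $Y$. Hence $\sigma_xY\subset Y$, and equality holds because $\sigma_x$ is an involution.

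The closed subgroup $\{v\in P:Y+(v,0)=Y\}$ therefore contains $2(X-X)$. A proper closed subgroup of $P$ is a countable union of translates of a proper subspace. Since $\nu(X)>0$, our subgroup is all of $P$. Thus
$$Y=P\times Q$$
for some $Q\subset[0,\infty)$. We have $0\in Q$, because $X\subset E_\infty\cap P$.

**Step 3: $k=d$ and $Q=\{0\}$.** Fix $x\in X$, $q\in Q$, and an orthonormal basis $e_1,\dots,e_k$ of $P$. For $\rho>q$ put
$$c_0(\rho)=\big(x+\sqrt{\rho^2-q^2}\,e_1,\ q\big),\qquad c_i(\rho)=(x+\rho e_i,0)\quad(1\le i\le k).$$
These points lie in $Y$, at distance $\rho$ from $(x,0)$. Let $O_{i,l}$ be the set of $\rho>q$ for which some $C\in\mathcal C$ satisfies
$$\rho\in\operatorname{int}I_x(C),\qquad\Phi(C)\subset B(c_i(\rho),1/l).$$

This set is open. It is also dense in $(q,\infty)$. Indeed, given $\rho_0>q$ and $s>0$, choose $C\in\mathcal C$ with $\Phi(C)\subset B(c_i(\rho_0),s)$. The interior of $I_x(C)$ is nonempty and lies within $s$ of $\rho_0$. For small $s$ it is contained in $O_{i,l}$.

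By Baire's theorem, some $\rho$ belongs to every $O_{i,l}$. Apply $(*)$ for each $l$ and let $l\to\infty$. We obtain a single $d$-plane $V\ni x$ with
$$c_i(\rho)\in\Phi(V\cap S(x,\rho))\qquad(0\le i\le k).$$
For $i\ge1$ this says $x+\rho e_i\in V$, so $P\subset V$. Since $k\ge d$, we get $P=V$. The case $i=0$ then gives $q=0$. Hence $Y=P\times\{0\}$, and $E_\infty=P$ is a $d$-plane. ∎

## 4. A Lipschitz graph

**Proposition 4.1.** *For $\theta_0\in(0,1)$ there is $\delta>0$ with the following property. Let $E$ be closed and connected, with $\operatorname{diam}E\ge1/\delta$. Let $F\subset E\cap B(0,1)$ be compact, with $0\in F$. Let $\mu$ have $d$-growth, be supported in $F$, and satisfy $\mu(F)\ge\theta_0$. If*
$$\int_0^{1/\delta}\varepsilon(x,\rho)^2\,\frac{d\rho}\rho\le\delta\qquad(x\in F),$$
*then some $d$-dimensional Lipschitz graph $\Gamma$ satisfies $\mu(\Gamma)\ge\theta_0/2$.*

*Proof.* We choose small constants in the following order: $\alpha$, depending only on $n$; then $\theta\ll\theta_0$; then $\eta\ll\alpha\theta_0$; and finally
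$$\delta\le\min\{\delta(\theta,\eta)/2,\ \alpha^{2d}\eta^2\}.$$
Implicit constants do not depend on these choices.

### Step 1: stopping

For $x\in F$ and dyadic $r\in\{2,1,\frac12,\dots\}$, call $(x,r)$ *dense* if $\mu(B(x,r))\ge\theta r^d$. For each dense pair, Lemma 3.1 gives a plane $P_{x,r}\ni x$ that is $\eta$-close to $E$ at $(x,r)$.

Rotate so that $P_{0,1}=\mathbb R^d\times\{0\}$, and put $E'=E\cap B(0,100)$. Then
$$|y^\perp|\le\eta\quad(y\in E'),\qquad\operatorname{dist}((t,0),E')\le\eta\quad(|t|\le99).\tag{4.1}$$

Call $(x,r)$ *good* if it is dense and $P_{x,r}$ is a graph over $\mathbb R^d$ of slope at most $\alpha$. Each $(x,2)$ is dense, and it is good by (4.1). Let $s(x)$ be the infimum of the dyadic $r$ such that $(x,r')$ is good for all dyadic $r'\in[r,2]$.

We have
$$|y-x|\le2|\pi y-\pi x|+s(x)\qquad(x\in F,\ y\in E').\tag{4.2}$$
Indeed, for $y\ne x$ let $r$ be the least dyadic number with $r\ge\max(s(x),|y-x|/100)$. Then $(x,r)$ is good, so $|y^\perp-x^\perp|\le\alpha|\pi y-\pi x|+2\eta r$. This gives (4.2).

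Define the $1$-Lipschitz function
$$D(t)=\inf_{x\in F}\big(s(x)+|t-\pi x|\big).$$
It satisfies $|t|-1\le\operatorname{dist}(t,\pi F)\le D(t)\le|t|+2$.

### Step 2: the graph

Call $(t,r)$ *admissible* if $r>0$ and $r\ge D(t)$. To each admissible pair we attach an affine map $L_{t,r}$ of slope at most $\alpha$. If $r\ge1$, put $L_{t,r}=0$. If $r<1$, choose $x\in F$ with $s(x)+|t-\pi x|<2r$ and the dyadic $r'\in[2r,4r)$, and let $L_{t,r}$ have graph $P_{x,r'}$.

From (4.1), (4.2) and $\eta$-closeness we get:

- **(P1)** $|y^\perp-L_{t,r}(\pi y)|\lesssim\eta r$ if $y\in E'$ and $|\pi y-t|\le100r$.
- **(P2)** If $r\le25$, every point of the graph of $L_{t,r}$ over $B(t,r)$ is within $C\eta r$ of $E'$.

Consequently, for admissible pairs with $r'\le25r$ and $|t-t'|\le25r$,
$$|L_{t,r}-L_{t',r'}|\lesssim\eta r\quad\text{on }B(t',r').\tag{4.3}$$
If $r'>25$, both maps vanish. Otherwise, combine (P2) for $(t',r')$ with (P1) for $(t,r)$.

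Let $Z=\{D=0\}\subset\pi F$. By (P1), exactly one point $y\in E'$ lies over each $t\in Z$; put $A(t)=y^\perp$. On $\mathbb R^d\setminus Z$ take a Whitney partition of unity $\{\chi_i\}$ with bounded overlap and
$$\operatorname{supp}\chi_i\subset B(t_i,r_i/2),\qquad r_i=D(t_i),\qquad|\nabla^k\chi_i|\lesssim r_i^{-k}\quad(k\le2).$$
Put $A=\sum_i\chi_iL_{t_i,r_i}$ there. Then:

- **(A1)** $|A-L_{t,r}|\lesssim\eta r$ on $B(t,10r)$ for every admissible $(t,r)$.
- **(A2)** $A$ is $2\alpha$-Lipschitz, and $|\nabla^2A|\lesssim\eta/D$ off $Z$.
- **(A3)** $|z^\perp-A(\pi z)|\lesssim\operatorname{dist}(z,E')+\eta D(\pi z)$ for all $z\in\mathbb R^n$.
- **(A4)** $\operatorname{supp}A\subset B(0,3)$ and $|A|\lesssim\eta$.

For (A1), use (P1) on $Z$. Off $Z$ use (4.3), since each relevant index has $r_i\le22r$ and $|t_i-t|\le21r$.

For (A2), fix $t\notin Z$ and put $L=L_{t,D(t)}$. By (4.3), the relevant maps $L_{t_i,r_i}-L$ have size $\lesssim\eta D(t)$ and slope $\lesssim\eta$ near $t$. Differentiating $A-L=\sum\chi_i(L_{t_i,r_i}-L)$ gives $|\nabla A(t)|\le\alpha+C\eta$ and $|\nabla^2A(t)|\lesssim\eta/D(t)$. This proves the Lipschitz bound for pairs with $2|t-t'|<D(t)$. For other pairs use (A1) with $r=2|t-t'|$.

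For $z\in E'$, (A3) follows from (P1) and (A1) with $t=\pi z$ and $r=D(t)$, or from the definition of $A$ if $t\in Z$. The general case follows because $A$ and $D$ are Lipschitz.

Finally, $r_i<1$ forces $|t_i|<2$. Together with (A1) for the pair $(0,2)$, this gives (A4).

Let $\Gamma$ be the graph of $A$. We use $W,\Omega,\Delta$ from Section 2 for this $A$ and $D$.

### Step 3: spheres control second differences

**Claim.** *Let $0<R\le2$ and $D(t)\le R$, and let $x\in F$ satisfy $|\pi x-t|\le D(t)$. Put $e(x,R)^2=\int_R^{3R}\varepsilon(x,\rho)^2\,d\rho/\rho$. Then*
$$\frac{|\varphi_R*A(\pi x)-x^\perp|}R\lesssim\alpha^{-d}e(x,R)+\eta\Delta(t,R)+\alpha^2\Omega(t,R).\tag{4.4}$$

Put $\Lambda=\nabla a_{t,R}$, so that $|\Lambda|\le2\alpha$. For $w\in\mathbb R^d$ write
$$f(w)=A(\pi x+w)-x^\perp,\qquad g(w)=(A-a_{t,R})(\pi x+w),\qquad D_x(w)=D(\pi x+w).$$
The function $f(w)-\Lambda w-g(w)$ is constant. For $|w|\le3R$ we have $D_x(w)\lesssim R$, and $|f(w)|\lesssim\alpha R$ by (A2) and (A3).

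Fix $\rho\in[R,3R]$. For unit vectors $\omega\in\mathbb R^d$ put
$$v=v(\omega)=\frac{\rho\,\omega}{\sqrt{1+|\Lambda\omega|^2}}.$$
This is an odd function of $\omega$. Let $\langle\cdot\rangle$ denote the average over $\omega$; for $d=1$ it is an average over two points. We first prove
$$\langle|f(v)+f(-v)|\rangle\lesssim\alpha^{-d}R\,\varepsilon(x,\rho)+\eta\langle D_x(v)\rangle+\alpha^2\langle|g(v)|\rangle.\tag{4.5}$$

This is trivial if $\varepsilon(x,\rho)\ge\alpha^d$. Otherwise take a cover at $(x,\rho)$ whose balls meet $E$, with plane $V$ and cost $\sigma<\alpha^d$. For $z\in V\cap S(x,\rho)$ we have $\operatorname{dist}(z,E')=\operatorname{dist}(z,E)$. Hence (2.1) and (A3) give $|z^\perp-x^\perp|\lesssim\alpha\rho$. So $V-x$ is the graph of a linear map $\Lambda'$ with $|\Lambda'|\lesssim\alpha$.

The equator is parametrized, with bounded distortion, by
$$\omega\mapsto x+(v',\Lambda'v'),\qquad v'=\frac{\rho\,\omega}{\sqrt{1+|\Lambda'\omega|^2}}.$$
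By (2.2) and (A3),
$$\langle|f(v')-\Lambda'v'|\rangle\lesssim\sigma\rho+\eta\langle D_x(v')\rangle.$$

The map $\Lambda'$ may oscillate with $\rho$, so we replace $v'$ by $v$. Both slopes are $O(\alpha)$, which gives $|v-v'|\lesssim\alpha\rho|\Lambda-\Lambda'|$. The functions $f-\Lambda'$ and $\eta D_x$ are $C\alpha$-Lipschitz. Therefore $u(\omega)=f(v)-\Lambda'v$ satisfies
$$\langle|u|\rangle\lesssim\sigma\rho+\eta\langle D_x(v)\rangle+\alpha^2\rho|\Lambda-\Lambda'|.\tag{4.6}$$

The odd part of $u$ controls the difference of the slopes. Indeed,
$$u(\omega)-u(-\omega)=2(\Lambda-\Lambda')v+g(v)-g(-v),$$
so, by equivalence of norms on linear maps,
$$\rho|\Lambda-\Lambda'|\lesssim\langle|(\Lambda-\Lambda')v|\rangle\lesssim\langle|u|\rangle+\langle|g(v)|\rangle.$$
Insert this in (4.6) and absorb the term $C\alpha^2\langle|u|\rangle$. Since $u(\omega)+u(-\omega)=f(v)+f(-v)$, letting $\sigma\downarrow\varepsilon(x,\rho)$ proves (4.5).

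For fixed $\omega$, the ratio $|v|/\rho$ lies in $[2/3,1]$ and is independent of $\rho$. As $\rho$ runs over $[R,3R]$, the points $v$ cover $\operatorname{supp}\varphi_R$ and stay in $\overline B(0,3R)$. Also
$$\varphi_R*A(\pi x)-x^\perp=\tfrac12\int\varphi_R(w)\big(f(w)+f(-w)\big)\,dw.$$
Integrate (4.5) in $\rho$. Polar coordinates and Cauchy–Schwarz give (4.4).

### Step 4: the energy of $A$

For each $t$ choose $x=x(t)\in F$ with $|\pi x-t|\le D(t)$. The kernel $\varphi_{2R}-\varphi_R$ annihilates affine maps and is supported in $B(0,4R)$. We estimate $W$ in three ranges.

If $D(t)\le R\le1$, then (A1) gives $|W(t,R)-W(\pi x,R)|\lesssim\eta D(t)/R$. By (4.4),
$$|W(t,R)|\lesssim\frac{\eta D(t)}R+\sum_{R'\in\{R,2R\}}\Big(\alpha^{-d}e(x,R')+\eta\Delta(t,R')+\alpha^2\Omega(t,R')\Big).$$

If $R<D(t)$, then $|W(t,R)|\lesssim\eta R/D(t)$. This follows from (A2) when $R\le D(t)/10$, and otherwise from (A1) with $r=D(t)$.

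If $R>1$, then $\|W(\cdot,R)\|_2\lesssim\eta/R$ by (A4).

For $R\le1$, $W(t,R)$ vanishes unless $|t|\le7$. Moreover $\int_0^2e(x,R)^2\,dR/R\lesssim\delta$ for every $x\in F$. Square the estimates and integrate, first in $R$ and then in $t$. Lemma 2.3 yields
$$\|\nabla A\|_2^2\lesssim\eta^2+\alpha^{-2d}\delta+\alpha^4\|\nabla A\|_2^2.$$
The left side is finite. By the choice of $\alpha$ and $\delta$,
$$\|\nabla A\|_2^2\lesssim\eta^2.\tag{4.7}$$

### Step 5: few points stop

If $s(x)=0$, then $x\in\Gamma$. If $s=s(x)>0$, then $(x,s)$ is good and $(x,s/2)$ is not. Let $F_{\rm LD}$ consist of those $x$ for which $(x,s/2)$ is not dense, and let $F_{\rm BA}$ consist of the others with $s>0$. We estimate their outer measures.

By (A3), $\operatorname{dist}(x,\Gamma)\lesssim\eta s(x)$, so $\mathcal H^d(\Gamma\cap B(x,s(x)/2))\gtrsim s(x)^d$. By Besicovitch's theorem, cover $F_{\rm LD}$ by such balls, centred at points $x_i\in F_{\rm LD}$, with bounded overlap. Then
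$$\mu^*(F_{\rm LD})\le\theta\sum_i s(x_i)^d\lesssim\theta\,\mathcal H^d(\Gamma\cap B(0,2))\lesssim\theta.$$

Let $x\in F_{\rm BA}$. The planes $P_{x,s}$ and $P_{x,s/2}$ pass through $x$ and approximate $E$, so they make an angle $O(\eta)$. Hence $P_{x,s}$ has slope at least $\alpha/2$. By (A3), its graphing map differs from $A$ by $O(\eta s)$ on $B(\pi x,s)$. Poincaré's inequality gives
$$\int_{B(\pi x,s)}|\nabla A|^2\gtrsim\alpha^2s^d.$$
Choose disjoint balls $B(\pi x_i,s_i)$ of this type whose fivefold dilates cover $\pi F_{\rm BA}$. By (4.2), the balls $B(x_i,12s_i)$ cover $F_{\rm BA}$. By $d$-growth and (4.7),
$$\mu^*(F_{\rm BA})\lesssim\sum_i s_i^d\lesssim\alpha^{-2}\eta^2.$$

The two bounds sum to at most $\theta_0/2$. Hence $\mu(\Gamma)\ge\theta_0/2$. ∎

## 5. A finite square function gives tangents

We use two standard facts [M, Theorems 8.13 and 6.2]. A Borel set of positive $\mathcal H^d$-measure contains a compact set of positive finite measure. For such a compact set $K$, at almost every $x\in K$,
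$$2^{-d}\le\limsup_{r\to0}\frac{\mathcal H^d(K\cap B(x,r))}{(2r)^d}\le1.$$

The set $G=\{x\in E:\int_0^1\varepsilon(x,r)^2\,dr/r<\infty\}$ is Borel. So is the set $\mathcal T$ of tangent points. Indeed, by compactness of the Grassmannian, $\mathcal T=\bigcap_k\bigcup_l\mathcal T_{k,l}$, where $\mathcal T_{k,l}$ is the closed set of $x\in E$ admitting a $d$-plane $V\ni x$ with $\operatorname{dist}(y,V)\le|y-x|/k$ for all $y\in E\cap B(x,1/l)$.

Suppose that $\mathcal H^d(G\setminus\mathcal T)>0$. By the facts above and Egorov's theorem, there are a compact set $F_1\subset G\setminus\mathcal T$ of positive finite measure and a constant $c=c(d)>0$ such that:

- $\int_0^r\varepsilon(x,\rho)^2\,d\rho/\rho\to0$ uniformly on $F_1$ as $r\to0$;
- $c\,\mathcal H^d(F_1\cap B(y,\rho))\le\rho^d$ for all $y$ and all $\rho$ below a fixed radius.

The lower bound on upper density gives $x_0\in F_1$ and arbitrarily small $r$ with $\mathcal H^d(F_1\cap B(x_0,r))\ge r^d/2$. Choose a compact set $F\subset F_1\cap B(x_0,r)$ containing $x_0$ and having measure at least $r^d/4$. For small $r$, the measure $\mu=c\,\mathcal H^d|_F$ has $d$-growth, and Proposition 4.1 applies after rescaling, with $\theta_0=c/4$. We obtain a Lipschitz graph $\Gamma$ with $\mathcal H^d(F\cap\Gamma)>0$.

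Choose $x\in F\cap\Gamma$ such that $\pi x$ is a density point of $\pi(F\cap\Gamma)$ and a point of differentiability of the graphing map. Let $T$ be the tangent plane of $\Gamma$ at $x$. For some $\theta_1>0$ and all small $\rho$ we have $\mu(B(x,\rho))\ge\theta_1\rho^d$. Also, every point of $T\cap B(x,\rho)$ is within $o(\rho)$ of $F$.

Fix a small $\eta>0$. For all small $\rho$, Lemma 3.1 gives a $d$-plane $P_\rho\ni x$ that is $\eta$-close to $E$ at $(x,\rho)$. Then $T\cap B(x,\rho)$ lies within $2\eta\rho$ of $P_\rho$, so these planes make an angle $O(\eta)$. Hence $E\cap B(x,\rho)$ lies within $C\eta\rho$ of $T$. Since $\eta$ is arbitrary, $x\in\mathcal T$, a contradiction.

This proves the "if" part of Theorem A(1). It also proves that of Theorem B, since $\varepsilon\le3\varepsilon_H$ when $d=1$.

For Theorem A(2), Lemma 2.1 shows that almost every $x$ with $\int_0^1\varepsilon_\lambda(x,r)^2\,dr/r<\infty$ has a tangent plane $T$. At such a point there are covers admissible for $\varepsilon_\lambda$ with arbitrarily small radius $r$ and cost. By Lemma 2.1 and (2.1), their planes $V$ are arbitrarily close to $T$.

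The normal sphere $S(x,r)\cap(x+V^\perp)$ misses the balls of such a cover, so it links $E$. A small rotation followed by a contraction carries it, without meeting $E$, to $S(x,r')\cap(x+T^\perp)$ for any $r'\le r$. Thus $x$ is a linked tangent point.

## 6. Tangents give a finite square function

In this section $\alpha=1/100$, and we may assume that $E$ has more than one point. Group the tangent points according to three choices from countable families: a plane close to the tangent plane, a radius on which the cone condition holds, and a much smaller cube containing the point. This writes $\mathcal T$ as a countable union of sets whose closures $K$ satisfy, after a similarity,
$$0\in K\subset\overline B(0,\tfrac12),\qquad\operatorname{diam}E>10,$$
$$|y^\perp-x^\perp|\le\alpha|\pi y-\pi x|\qquad(x\in K,\ y\in E\cap B(0,10)).\tag{6.1}$$
For Theorem A(2), group only the linked tangent points and put the origin at one of them. Then small spheres about $0$ in $\{0\}\times\mathbb R^m$ link $E$.

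By Kirszbraun's theorem, $K$ lies on the graph of an $\alpha$-Lipschitz map $A$ that vanishes for $|t|\ge1$. In particular, $\mathcal T$ is countably rectifiable. Put $D=\operatorname{dist}(\cdot,\pi K)$. By (6.1),
$$|y^\perp-A(\pi y)|\le2\alpha D(\pi y)\qquad(y\in E\cap B(0,10)).\tag{6.2}$$

Fix $x\in K$, $R\le1/2$ and $r\in[R,2R]$. Put $t=\pi x$, $S=S(x,r)$ and $a=a_{t,R}$. Let $V\ni x$ be the graph of $a$, and define
$$g=|A-a|+2\alpha D,\qquad N=\{y:|y^\perp-a(\pi y)|\le g(\pi y)\},$$
$$h(z)=4|A-a|(\pi z)+2D(\pi z)\qquad(z\in V).$$
The set $N$ contains $V$ and $E\cap B(0,10)$. The function $h$ is $3$-Lipschitz, vanishes at $x$, and satisfies $h(z)\ge\operatorname{dist}(z,K)$.

If $y\in N\cap S$ and $z$ is a nearest point of the equator, then
$$|y-z|\le2\operatorname{dist}(y,V)\le2g(\pi y)\le2g(\pi z)+8\alpha|y-z|.$$
Thus $|y-z|\le4g(\pi z)\le h(z)$. The balls given by Lemma 2.2 therefore cover $N\cap S$, and each meets $E$. Hence
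$$\varepsilon(x,r)\lesssim r^{-d}\int_{V\cap S}h\,d\mathcal H^{d-1}.\tag{6.3}$$

**The same bound for $\varepsilon_\lambda$ in the linked case.** By (6.2), the set
$$U=\{y:|\pi y|<3,\ 2\alpha D(\pi y)<|y^\perp-A(\pi y)|<3\}$$
is disjoint from $E$. The map $\psi(y)=y^\perp-A(\pi y)$ is a homotopy equivalence from $U$ to $\mathbb R^m\setminus\{0\}$. The small vertical spheres about $0$ lie in $U$, generate $\widetilde H_{m-1}(U;\mathbb Z_2)=\mathbb Z_2$, and link $E$. So a sphere in $U$ links $E$ exactly when its image under $\psi$ is homologically nontrivial.

A normal sphere disjoint from our balls misses $N$, and hence lies in $U$. On it, $|A-a|(\pi y)<|y^\perp-a(\pi y)|$. Thus $\psi$ is homotopic there, in $\mathbb R^m\setminus\{0\}$, to $y\mapsto y^\perp-a(\pi y)$. The latter map carries the sphere bijectively onto an ellipsoid centred at $0$. So the sphere links $E$, and (6.3) holds for $\varepsilon_\lambda$.

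**The same bound for $\varepsilon_H$ when $d=1$.** Put $S^\pm(x,r)=\{y\in S(x,r):\pm(\pi y-\pi x)>0\}$. Call $x\in K$ *exceptional* if, for arbitrarily small $r$, one of these two sets misses $E$. We show that there are at most two exceptional points.

Let $E_0=E\cap B(0,10)$. By (6.1), $x$ is the only point of $E_0$ over $\pi x$. If $S^\pm(x,r)$ misses $E$, then
$$\{y\in E_0:\pm(\pi y-\pi x)>0,\ |y-x|>r\}$$
is open and closed in $E_0$. This set or its complement is a relatively clopen set $H_x$ with
$$E_0\cap\{\pi y>\pi x+r\}\subset H_x\subset\{\pi y\ge\pi x-r\}.$$
Suppose that $x_1,x_2,x_3$ are exceptional, with increasing projections. For suitably small radii, $H_{x_1}\setminus H_{x_3}$ contains $x_2$ and lies in $B(0,2)$. It is then a nonempty proper clopen subset of $E$, which is impossible.

For every other $x\in K$ and all small $r$, both sets $E\cap S^\pm(x,r)$ are nonempty. By (6.1), the nearest equator point to any of their points is the one $z_\pm$ on the same side. They therefore lie within $h(z_\pm)$ of $z_\pm$, and (6.3) holds for $\varepsilon_H$.

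**Conclusion.** The plane $V$ and the function $h$ do not depend on $r\in[R,2R]$. Cauchy–Schwarz and polar coordinates in $V$ give
$$\int_R^{2R}\Big(r^{-d}\int_{V\cap S(x,r)}h\,d\mathcal H^{d-1}\Big)^2\frac{dr}r\lesssim R^{-d-2}\int_{V\cap B(x,2R)}h^2\,d\mathcal H^d\lesssim\Omega(t,R)^2+\Delta(t,R)^2.\tag{6.4}$$
Since $D=0$ on $\pi K$, Lemma 2.3 shows that the right side is integrable against $dR/R$ on $(0,1/2)$ for almost every $t\in\pi K$. The projection $\pi$ is bi-Lipschitz on $K$, and the coefficients are bounded. So the relevant square function is finite almost everywhere on $K$. This completes the proofs of Theorems A and B. ∎

## 7. Proof of Theorem C

Constants may now depend on the Ahlfors regularity constant. Call a nonnegative function on $E\times(0,\operatorname{diam}E)$ *Carleson* if it satisfies the estimate imposed on $\varepsilon^2$ in Theorem C. We use two known results about Ahlfors regular sets.

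**(DS)** Suppose that, for each $\eta>0$, the indicator function of the set of pairs $(x,r)$ at which no $d$-plane is $\eta$-close to $E$ is Carleson. Then $E$ is uniformly rectifiable. This follows from the bilateral weak geometric lemma [DS2, Theorem I.2.4].

**(T)** If $E$ is uniformly rectifiable, then $b^2$ is Carleson, where the minimum below is over $d$-planes:
$$b(x,R)^2=\min_V R^{-d-2}\Big(\int_{E\cap B(x,R)}\operatorname{dist}(y,V)^2\,d\mathcal H^d+\int_{V\cap B(x,R)}\operatorname{dist}(z,E)^2\,d\mathcal H^d\Big).$$
Tolsa [T, Theorem 1.2] proves this for the square of his Wasserstein coefficient $\alpha_2$. We have $b\lesssim\alpha_2$, because a transport plan must move each point of one support at least its distance to the other.

### Sufficiency

Suppose that $\varepsilon^2$ is Carleson. Normalize $\mu=c\,\mathcal H^d|_E$ to have $d$-growth. Choose $\theta$ with $\mu(B(x,r))\ge2\theta r^d$ for all $x\in E$ and $r<\operatorname{diam}E$. Fix $\eta$, let $\delta=\delta(\theta,\eta)$, and put
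$$J(y,r)=\int_{\delta r}^{r/\delta}\varepsilon(y,\rho)^2\,\frac{d\rho}\rho.$$

Suppose that $r\le\delta\operatorname{diam}E$ and that no plane is $\eta$-close at $(x,r)$. By Lemma 3.1 and inner regularity, $\mu\{y\in B(x,r):J(y,r)\le\delta\}\le\theta r^d$. Hence
$$1\le\frac1{\delta\theta r^d}\int_{B(x,r)}J(y,r)\,d\mu(y).$$
Integrate against $d\mu(x)\,dr/r$ over these pairs, with $x\in B(x_0,R_0)$ and $r\le\delta R_0$. By Fubini and the hypothesis, the result is at most $C_\eta R_0^d$. The scales $\delta R_0<r<R_0$ contribute at most $R_0^d\log(1/\delta)$. Thus (DS) applies.

### Necessity

Suppose that $E$ is uniformly rectifiable. Let $x\in E$, let $20R<\operatorname{diam}E$, and let $V\ni x$ be any $d$-plane. Write $\ell(y)=\operatorname{dist}(y,V)$, and define on $V$
$$h_1(z)=\sup_{y\in E\cap\overline B(x,2R)}\big(4\ell(y)-|y-z|\big)_+,\qquad h=h_1+\operatorname{dist}(\cdot,E).$$
The function $h$ is $2$-Lipschitz and is at most $10R$ on $V\cap\overline B(x,2R)$. If $r\in[R,2R]$, $y\in E\cap S(x,r)$, and $z$ is a nearest equator point, then $|y-z|\le2\ell(y)\le h(z)$. So Lemma 2.2 gives (6.3) with this $h$.

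The set $\{h_1>\tau\}$ is covered by the balls $B(y,4\ell(y))$ with $y\in E\cap\overline B(x,2R)$ and $\ell(y)>\tau/4$. Take a disjoint Vitali subfamily with centres $y_i$. Lower regularity on the balls $B(y_i,\ell(y_i)/2)$ gives
$$\mathcal H^d\{h_1>\tau\}\lesssim\sum_i\ell(y_i)^d\lesssim\mathcal H^d\{y\in E\cap B(x,4R):\ell(y)>\tau/8\}.$$
Integrate against $\tau\,d\tau$ and use the first inequality in (6.4). We obtain
$$\int_R^{2R}\varepsilon(x,r)^2\,\frac{dr}r\lesssim R^{-d-2}\Big(\int_{E\cap B(x,4R)}\ell^2\,d\mathcal H^d+\int_{V\cap B(x,2R)}\operatorname{dist}(z,E)^2\,d\mathcal H^d\Big).\tag{7.1}$$

Now fix $x'\in E$ and a plane $V'$ attaining $b(x',20R)$. For $x\in E\cap B(x',R)$,
$$\int_R^{2R}\varepsilon(x,r)^2\,\frac{dr}r\lesssim b(x',20R)^2+\frac{\operatorname{dist}(x,V')^2}{R^2}.$$
This is trivial if $\operatorname{dist}(x,V')>R$. Otherwise it follows from (7.1) applied to the translate of $V'$ through $x$. Integrating in $x$ gives
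$$R^{-d}\int_{E\cap B(x',R)}\int_R^{2R}\varepsilon(x,r)^2\,\frac{dr}r\,d\mathcal H^d(x)\lesssim b(x',20R)^2.$$

Finally, integrate against $d\mathcal H^d(x')\,dR/R$ over $x'\in E\cap B(x_0,2R_0)$ and $R<R_0/20$. By Fubini, lower regularity and (T), the required estimate holds for the scales $r<R_0/20$. The remaining scales contribute $O(R_0^d)$ because $\varepsilon$ is bounded. ∎

## References

[AS] J. Azzam and R. Schul, *An analyst's traveling salesman theorem for sets of dimension larger than one*, Math. Ann. 370 (2018).

[BCGJ] C. Bishop, L. Carleson, J. Garnett and P. Jones, *Harmonic measures supported on curves*, Pacific J. Math. 138 (1989).

[BJ] C. Bishop and P. Jones, *Harmonic measure, $L^2$ estimates and the Schwarzian derivative*, J. Anal. Math. 62 (1994).

[CET] E. Casey, M. Engelstein and T. Toro, *Characterizing higher-dimensional Hölder domains via spherical geometric functions*, arXiv:2610.13866.

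[CTV] E. Casey, X. Tolsa and M. Villa, *Quantitative Carleson's conjecture for Ahlfors regular domains*, arXiv:2505.10666.

[DS1] G. David and S. Semmes, *Singular integrals and rectifiable sets in $\mathbb R^n$*, Astérisque 193 (1991).

[DS2] G. David and S. Semmes, *Analysis of and on Uniformly Rectifiable Sets*, Amer. Math. Soc., 1993.

[FTV] I. Fleschler, X. Tolsa and M. Villa, *Carleson's $\varepsilon^2$ conjecture in higher dimensions*, Invent. Math. (2025); arXiv:2310.12316.

[HV] M. Hyde and M. Villa, *Cone and paraboloid points of arbitrary subsets of Euclidean space*, arXiv:2103.01789.

[JTV] B. Jaye, X. Tolsa and M. Villa, *A proof of Carleson's $\varepsilon^2$-conjecture*, Ann. of Math. 194 (2021).

[L] J.-C. Léger, *Menger curvature and rectifiability*, Ann. of Math. 149 (1999).

[M] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge Univ. Press, 1995.

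[T] X. Tolsa, *Mass transport and uniform rectifiability*, Geom. Funct. Anal. 22 (2012); arXiv:1103.1543.

[TW] X. Tolsa and T. Wang, *Characterization of $C^{1,\alpha}$-domains in terms of Carleson-type $\varepsilon$-coefficients*, arXiv:2610.20207.

[V] M. Villa, *Tangent points of lower content $d$-regular sets and $\beta$ numbers*, arXiv preprint, December 2017; J. London Math. Soc. (2020).
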